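# Distributed (1+ε)-Approximate Mincost Flow with Vertex Capacities in Almost Optimal Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a randomized CONGEST algorithm for $(1+\epsilon)$-approximate mincost flow in undirected graphs with capacities and costs on both edges and vertices. It takes $(\sqrt n+D)\cdot n^{o(1)}\cdot\epsilon^{-5}$ rounds, where $D$ is the hop diameter. For $\epsilon\ge n^{-o(1)}$ this matches the known lower bound up to a subpolynomial factor, and it answers an open problem of Haeupler, Jiang, Long, Saranurak and Wang. Comparable bounds were known only for uncapacitated problems and for maximum flow with edge capacities.

The algorithm extends to $k$ commodities with arbitrary demand vectors. On a PRAM it takes $m^{1+o(1)}k\epsilon^{-5}$ work and $m^{o(1)}\epsilon^{-5}$ depth, whereas the previous almost-optimal algorithm required $\epsilon\ge1/\mathrm{polylog}(n)$. The main tool is a boosting theorem that turns any $\alpha$-approximate primal–dual mincost flow solver into a $(1+\epsilon)$-approximate one at a $\mathrm{poly}(\alpha,\log n,1/\epsilon)$ overhead.

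## 1 Introduction

In the CONGEST model the input graph is also the communication network, and each edge carries $O(\log n)$ bits per round. Approximating an $s$-$t$ distance or a minimum $s$-$t$ cut requires $\tilde\Omega(\sqrt n+D)$ rounds [DHK+12].

Two kinds of undirected flow problems have $(1+\epsilon)$-approximate algorithms that almost match this bound. One has costs but no capacities, namely shortest paths and transshipment [BFKL21, ZGY+22, RGH+22]. The other is maximum flow with edge capacities and no costs [GKK+15].

Much less is known when costs and capacities appear together, or when capacities sit on vertices. Interior point methods pay an extra polynomial factor [FGL+21, dV23]. Other algorithms depend polynomially on the cut size [JM23] or on the length of the flow paths [HHS23]. The almost-linear sequential algorithms for several commodities [CGS25, Kol26] call a mincost flow solver with no known low-depth implementation of comparable work.

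Haeupler, Jiang, Long, Saranurak and Wang [HJL+25] closed the corresponding gap in the parallel setting. They left the distributed setting as an open problem:

> *Can approximate mincost flow be computed in almost the same number of rounds as a shortest path?*

### 1.1 Our Results

The answer is yes, even with vertex capacities.

The input is a connected undirected graph $G$ with $n$ vertices and $m$ edges. Every vertex and edge has a positive integer capacity and a nonnegative integer cost. We are also given a budget $B\ge1$ and integer demand vectors $b_1,\dots,b_k$, each summing to zero and not all zero. All these numbers, as well as $k$ and $1/\epsilon$, are at most $n^{O(1)}$.

Let $\lambda^*$ be the largest $\lambda$ such that $\lambda b_1,\dots,\lambda b_k$ can be routed simultaneously within the capacities and the budget. For one source–sink pair this is the mincost flow problem of [HJL+25].

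**Theorem 1.1.** *There is a CONGEST algorithm that, with high probability, computes a flow within the capacities and the budget with $\lambda\ge(1-\epsilon)\lambda^*$ in*
$$k\cdot\epsilon^{-5}\cdot2^{O(\log^{7/8}n)}\cdot(\sqrt n+D)$$
*rounds. Every vertex learns the flow of each commodity on its incident edges. If the topology is known in advance, $\sqrt n+D$ can be replaced by the shortcut quality $\mathrm{SQ}(G)$.*

For $k,1/\epsilon\le n^{o(1)}$ the first bound is optimal up to a subpolynomial factor [DHK+12]. Shortcut quality is the parameter that governs approximate shortest paths on each individual topology [HWZ21].

**Corollary 1.2.** *A $(1+\epsilon)$-approximate minimum $s$-$t$ cut, consisting of vertices and edges, can be computed within the same bounds with $k=1$.*

**Parallel algorithms.** The same algorithm strengthens the parallel bound for concurrent flow.

**Theorem 1.3.** *The flow of Theorem 1.1 can be computed with $mk\epsilon^{-5}2^{O(\log^{7/8}n)}$ work and $\epsilon^{-5}2^{O(\log^{7/8}n)}$ depth.*

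The algorithm of [HJL+25] needs $\epsilon\ge1/\mathrm{polylog}(n)$. It uses shortcuts that preserve lengths up to $1+\epsilon$, and at almost-linear size the step bound of such shortcuts is superpolynomial in $1/\epsilon$ [ABP18].

**What is not covered.** We do not obtain the polylogarithmic depth also asked for in [HJL+25]. For $k>1$ we treat only the concurrent problem.

### 1.2 Our Techniques

**Boosting with costs and capacities together.** Approximation can be boosted for pure congestion [She13] and for pure cost [She17, Zuz23]. For mincost flow, the template of [HHL+24, HJL+25] boosts congestion but needs the cost to be $(1+\epsilon)$-accurate already. Lemma 8.1 removes this requirement, so shortcuts with a large length slack suffice.

**Flow shortcuts built by aggregation.** Our shortcuts follow the hierarchy of stars in [HHL+24, HLSW25, HJL+25] and the bootstrapping of [Coh00]. Those flow shortcuts, when computed efficiently, rely on length-constrained expander decompositions and explicit routing paths [HHT24]. We use a weaker decomposition that needs only sums over neighborhoods and over connected clusters. It is based on the cut-matching game [KRV09] with imperfect matchings, as in [RST14].

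### 1.3 Organization

Section 2 is an overview and Section 3 fixes notation. Section 4 computes flows along short walks. Sections 5 and 6 build the decomposition and the shortcuts. Section 7 obtains a crude solver, and Section 8 boosts it.

## 2 Overview

**From a crude solver to an accurate one.** Multiplicative weights reduces the problem to finding, for given lengths, a flow of almost optimal cost and moderate congestion. We maintain a flow that respects the capacities and the cost bound but may route the wrong demand. We ask a crude solver to route the missing demand at cost $\epsilon$, allowing it generous capacities.

If it fails, it returns prices that explain why, and these give a direction of improvement. The prices have a cost part and a capacity part. The capacity part may be enormous on a few vertices, which would ordinarily force a tiny step size. However, our flow and the optimal flow both respect the original capacities, so this part has little total effect on either. We discard it, and the rest is bounded by a multiple of the lengths.

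**The crude solver.** We add stars to the graph so that every path has a replacement with $n^{o(1)}$ steps. Flows along so few steps can be computed by dynamic programming. Flow that uses a star is then rerouted inside the cluster on which the star was built.

Each star is a contracted copy of a connected cluster. The augmented graph is therefore a minor of a few stacked copies of the input, which makes it cheap to simulate.

## 3 Preliminaries

We assume that $n$ is large and $\epsilon\le1/2$.

### 3.1 Networks and Flows

A *network* is a connected bipartite graph whose sides are *junctions* $X$ and *hubs* $E$. A hub $e$ has a capacity $U(e)$, a length $c(e)$, and a designated adjacent junction $x_e$ called its *port*. Distinct hubs have distinct ports.

All networks have $n^{O(1)}$ nodes, and their capacities and lengths lie in $[n^{-O(1)},n^{O(1)}]$. Zero lengths are allowed only in Section 8.2.

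To turn $G$ into a network $N$, create a hub with a pendant port for every vertex and every edge. Whenever an edge is incident to a vertex, join their hubs through a new junction. Place the demands on the ports of the vertex hubs, and divide all costs by $B$ to obtain the lengths.

A *walk* is a sequence $P=(x_0,e_1,x_1,\dots,e_r,x_r)$ of consecutively adjacent junctions and hubs, with $r\ge0$. For a function $w$ on hubs, let $w(P)=\sum_jw(e_j)$.

A *flow* $f$ assigns nonnegative weights to pairs of a commodity and a walk. Its total weight is $|f|$. Its *load* $\mathrm{ld}_f(e)$ is the total weight of the visits to $e$. It *routes* the demand $\partial f\in\mathbb R^{k\times X}$, in which a walk counts positively at its start and negatively at its end. Define
$$\mathrm{cong}(f)=\max_e\frac{\mathrm{ld}_f(e)}{U(e)},\qquad \mathrm{cost}_w(f)=\langle w,\mathrm{ld}_f\rangle,\qquad \|f\|=\max\{\mathrm{cong}(f),\mathrm{cost}_c(f)\}.$$
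Our task is to route the largest possible multiple of $b$ with norm at most $1$.

We store a flow by the net amount of each commodity on each edge of the network. Decomposing these amounts into simple walks from supplies to demands never increases a load.

Let $T_w(b)$ be the minimum $w$-cost of routing $b$ when capacities are ignored. If $w=y+\mu c$ with $y\ge0$ and $\mu\ge0$, then
$$\mathrm{cost}_w(f)\le(\langle U,y\rangle+\mu)\,\|f\|.\tag{1}$$
We call $(y,\mu)$ an *obstruction* for $b$ if $T_{y+\mu c}(b)>\langle U,y\rangle+\mu$. By (1), an obstruction rules out routing $b$ with norm at most $1$.

### 3.2 The Minor-Aggregation Model

In a Minor-Aggregation round [ZGY+22], each edge first chooses whether to be contracted. Each resulting component then learns an aggregate, such as a sum, of $\tilde O(1)$-bit values chosen by its nodes. Finally it learns an aggregate of values chosen by its incident edges, which see the first aggregates at both of their ends.

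We use three standard facts [ZGY+22, GZ22]:

- An algorithm for a minor of a graph can be run on the graph itself.
- A demand can be routed along a spanning tree in $\tilde O(1)$ rounds.
- One round reduces to $\tilde O(1)$ steps of neighbor communication and of aggregation over disjoint connected parts.

Let $N^{(\rho)}$ consist of $\rho$ copies of $N$, with the copies of each node joined into a clique. From Section 4 on, a *round* is a Minor-Aggregation round on $N^{(\rho)}$ with $\rho=2^{O(\log^{1/4}n\log\log n)}$.

**Lemma 3.1.** *One such round can be simulated in $\mathrm{poly}(\rho)\cdot\tilde O(\sqrt n+D)$ CONGEST rounds, or in $\mathrm{poly}(\rho)\cdot\tilde O(\mathrm{SQ}(G))$ rounds if the topology is known. On a PRAM it takes $\tilde O(\rho^2m)$ work and $\tilde O(1)$ depth.*

*Proof.* Each vertex of $G$ simulates the copies of its own hub and port. Both endpoints of an edge simulate the copies of the four nodes created for that edge. Neighbor communication then costs $\mathrm{poly}(\rho)$ rounds.

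Consider disjoint connected parts of $N^{(\rho)}$. A part with no copy of a vertex hub is handled locally. In any other part, the copies of vertex hubs form a connected set in the strong product $G\boxtimes K_\rho$, and the remaining nodes report to them locally.

This product has $\rho n$ vertices and diameter $O(D)$, and $G$ simulates it with overhead $\rho^2$. Aggregation over disjoint connected parts of it takes $\tilde O(\sqrt{\rho n}+D)$ rounds.

Projected to $G$, the parts are connected and each vertex lies in at most $\rho$ of them. With known topology, aggregation over such parts takes $\mathrm{poly}(\rho)\cdot\tilde O(\mathrm{SQ}(G))$ rounds [ALH+22]. The PRAM bound follows from parallel connectivity. ∎

The only optimization algorithm we use as a black box is the following.

**Theorem 3.2 ([ZGY+22]).** *Given a connected graph with polynomially bounded positive edge lengths and a demand vector, one can compute in $2^{O((\log n\log\log n)^{3/4})}$ Minor-Aggregation rounds, with high probability, $1$-Lipschitz potentials whose inner product with the demand is at least half of the optimal transshipment cost.*

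Give every edge at hub $e$ the length $w(e)/2$ and apply this to each commodity. We obtain $\phi\in\mathbb R^{k\times X}$ with $\langle\phi,b\rangle\ge T_w(b)/2$ and $|\phi_i(x)-\phi_i(x')|\le w(e)$ whenever $x$ and $x'$ are adjacent to $e$.

We describe all algorithms in exact arithmetic. Floating-point numbers with $O(\log n)$ bits suffice, because all estimates tolerate errors of $n^{-C}$ for a large constant $C$. The resulting errors in flow conservation are routed along a spanning tree.

## 4 Flows along Short Walks

Give each hub a positive integer *size* $s(e)$ and fix $h\ge1$. Let $p,q\in\mathbb R_{\ge0}^{k\times X}$ be supplies and demands with $\|p\|_1=\|q\|_1$. A walk $P$ of commodity $i$ is *admissible* if it goes from the support of $p_i$ to the support of $q_i$ and $s(P)\le h$.

The *resources* are the positive entries of $p$ and $q$, the hubs, and optionally the classes of a partition of the hubs into $O(\log n)$ classes. Resource $r$ has a capacity $u_r$, which for an entry of $p$ or $q$ is that entry.

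A walk consumes one unit of its supply and one unit of its demand. Each visit to a hub consumes one unit of the hub and one unit of its class. For prices $z$ on resources, $z(P)$ is the price of everything that $P$ consumes.

**Lemma 4.1.** *For $0<\eta<1$, in $k\cdot\mathrm{poly}(h,1/\eta,\log n)$ rounds we can compute a flow $f$ on admissible walks that respects all resources, and prices $z\ge0$, such that:*

1. *Every admissible walk has $z(P)\ge1$, and $\sum_ru_rz_r\le|f|+\eta\|p\|_1$.*
2. *All prices are at most $2$ and are multiples of one number that is at least $1/\mathrm{poly}(h,1/\eta,\log n)$.*
3. *For any function $g$ on junctions, each junction can compute, within the same number of rounds, the $f$-weighted sum of $g$ over the other ends of the walks that start there. The same holds for walks that end there.*

The method is sign-gradient descent in the style of [AK09], with path counting as in [Coh95, HHS23].

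*Proof.* Normalize $\|p\|_1=1$. A walk consumes at most $d=2h+2$ units, and there are at most $W=n^{O(h)}$ admissible walks. Let $\gamma$ be a small constant multiple of $\eta/d$, and let $\theta=\gamma^{-1}\ln(2W/\gamma)$. Define
$$f_z(P)=\frac\gamma W\,e^{\theta(1-z(P))},\qquad \Psi(z)=\sum_ru_rz_r+\frac{|f_z|}{\theta}.$$
If $L_r$ is the consumption of $r$ under $f_z$, then $\partial\Psi/\partial z_r=u_r-L_r$.

Start with price $1$ on supplies and $0$ elsewhere, so that $\Psi\le2$. Let $\delta=1/\lceil4\theta d/\gamma\rceil$. In each step, simultaneously for all $r$:

- raise $z_r$ by $\delta$ if $z_r<1$ and $L_r>(1+\gamma)u_r$;
- lower $z_r$ by $\delta$ if $z_r>0$ and $L_r<(1-\gamma)u_r$.

Let $V$ be the sum of $|L_r-u_r|$ over the resources that would change. During a step each $L_r$ changes by a factor within $e^{\pm\gamma/4}$. So each of these differences keeps its sign and at least half of its size, and $\Psi$ drops by at least $\delta V/2$. Since $\Psi\ge0$, we reach $V\le\gamma$ within $4/(\delta\gamma)$ steps. We stop there.

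*The flow.* Walks with $z(P)\ge1$ have total weight at most $\gamma$. Summing $L_r$ over supplies therefore gives $|f_z|\le1+3\gamma\le2$. The total overload $\sum_r(L_r-u_r)_+$ is at most $2d\gamma+V+d\gamma\le4d\gamma$. The three terms account for resources overloaded by a factor at most $1+\gamma$, resources that would be raised, and resources of price $1$.

Obtain $f$ by multiplying each walk by $\min\{1,u_r/L_r\}$ for every unit of every resource $r$ that it consumes. Then $f$ respects all resources. The weight lost is at most the total overload.

*The prices.* From $f_z(P)\le2$ we get $z(P)\ge1-\gamma$. A resource with positive price either has $u_r\le L_r/(1-\gamma)$ or contributes to $V$. Hence
$$\sum_ru_rz_r\le\frac1{1-\gamma}\sum_Pf_z(P)z(P)+V\le\frac{|f_z|+d\gamma}{1-\gamma}+\gamma\le|f|+O(d\gamma).$$
Output $z/(1-\gamma)$.

*Implementation.* In both $f_z$ and $f$, the weight of a walk is a product of factors belonging to its start, its hubs and its end. Dynamic programming over the size computes the weighted sums of all prefixes and suffixes by summing over neighborhoods. These sums give the consumptions, the net amounts on edges, and item 3. ∎

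We write $z^+$, $z^-$ and $y$ for the prices of supplies, demands and hubs. By item 1 and weak duality, $|f|$ is within $\eta\|p\|_1$ of the maximum.

## 5 A Length-Constrained Decomposition

Let $\kappa=2^{\lceil\sqrt{\log n}\rceil}$.

**Lemma 5.1.** *We are given sizes $s$, a bound $h\le n^{O(1)}$, and hub weights $A$ whose nonzero values lie in $[n^{-O(1)},n^{O(1)}]$. In $(h\kappa)^{O(1)}$ rounds we can compute disjoint connected subnetworks $S$, called clusters, a set $K_S$ of positive-weight hubs in each, called its kernel, and a function $a'\ge0$ on hubs. Every hub of a cluster has its port in that cluster. With high probability, for $K=\bigcup_SK_S$:*

1. *$A(E\setminus K)+\langle U,a'\rangle\le A(E)/(2\kappa)$, and the nonzero values of $a'$ are at least $(h\kappa)^{-O(1)}$.*
2. *A walk with $s(P)\le h$ and $a'(P)<1$ meets at most one kernel.*
3. *Let $b$ be any demand on the ports of $K_S$ with $\sum_i|b_i(x_e)|\le A(e)$. Then $b$ can be routed inside $S$ with congestion at most $\kappa^{13}$, along walks of size at most $\kappa^6h$ from supplies to demands.*

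### 5.1 The Algorithm

Set $\eta=\kappa^{-2}$ and $h'=\kappa^5h$. We maintain disjoint connected subnetworks, called *instances*, in which some hubs are *active*. A hub always stays with its port. Initially the whole network is one instance, $a'=0$, and all hubs of positive weight are active.

In each generation all instances play the following game in parallel. Each then becomes a cluster or is split.

**The game.** Fix an instance with active weight $a>0$. Identify its active hubs with their ports and let $\pi=A/a$. The game has $R=\Theta(\log^2n)$ turns, and turn $j$ builds a stochastic matrix $M_j$ on these ports.

1. Draw a standard Gaussian vector $g$ and compute $u=M_{j-1}\cdots M_1(g/\sqrt\pi)$.
2. Write the active weight as $p+q$ with $\|p\|_1=\|q\|_1=a/2$. Here $p$ is supported where $u$ is at most its weighted median, and $q$ where $u$ is at least that median. The median is found by binary search.
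3. Apply Lemma 4.1 inside the instance with size bound $h'$, hub capacities $\kappa^{12}U$ and accuracy $\eta$. If $|f|<(1-2\eta)a/2$, stop and split the instance.
4. Otherwise view $f$ as a fractional matching between $p$ and $q$. Complete it by matching the leftover supply to the leftover demand proportionally, and call the added pairs *fake*. The chain $M_j$ stays put with probability $1/2$. Otherwise it moves to a partner chosen in proportion to the matched amount.

Each $M_j$ is reversible with respect to $\pi$. It can be applied to a vector using item 3 of Lemma 4.1 and aggregation over the instance.

**Forming a cluster.** If all $R$ turns succeed, the instance becomes a cluster. Consider the random walk that starts at a port $x$ and takes steps of $M_R,\dots,M_1$. Put $x$ in the kernel if this walk uses a fake pair with probability at most $1/8$. These probabilities are computed by applying the non-fake parts of the matrices to the all-ones vector.

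**Splitting.** If a turn fails, its prices satisfy
$$\langle p,z^+\rangle+\langle q,z^-\rangle+\kappa^{12}\langle U,y\rangle<(1-\eta)a/2.\tag{2}$$
For $\tau\in[0,1-\eta/2]$, let $X_1$ be the supply ports with $z^+\le\tau$. Let $X_2$ be the demand ports with $z^-\le1-\eta/2-\tau$.

For uniform $\tau$, (2) bounds the expected supply outside $X_1$ plus demand outside $X_2$ by $(1-\eta/2)a/2$. Hence some $\tau$ gives $p(X_1)\ge\eta a/4$ and $q(X_2)\ge\eta a/4$. By item 2 of Lemma 4.1 we can find it by trying all relevant thresholds.

Every walk from $X_1$ to $X_2$ inside the instance has $s(P)>h'$ or $y(P)\ge\eta/2$. Set $a''=\frac{2h'}{\eta h}\,y$ and add it to $a'$. Under the lengths $s+ha''$, the distance from $X_1$ to $X_2$ in the instance is at least $h'$.

Let $\varphi$ be the distance from $X_1$ under these lengths, truncated at $h'$. It is computed by $h'$ Bellman–Ford iterations. Among the $h'/(4h)$ thresholds $2h,6h,10h,\dots$ below $h'$, some $\sigma$ has active weight at most $4ah/h'$ on the ports with $|\varphi-\sigma|<2h$. Deactivate the corresponding hubs.

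Finally, divide the junctions according to whether $\varphi\le\sigma$, and let each hub follow its port. The connected components of the two sides that contain an active hub are the new instances.

### 5.2 Proof of Lemma 5.1

**Claim 5.2.** *With high probability, every game that completes $R$ turns has $(M_R\cdots M_1)(x,x')\le\frac98\pi(x')$ for all $x,x'$.*

*Proof.* This is the potential argument of [KRV09]. Let $M$ be the current product, let $F_x(x')=M(x,x')/\sqrt{\pi(x')}$, and let $\Phi=\sum_x\pi(x)\|F_x-\sqrt\pi\|^2$. Initially $\Phi\le n^{O(1)}$. By convexity, a turn decreases $\Phi$ by at least $\frac14\mathbb E\|F_x-F_{x'}\|^2$, where the expectation is over a matched pair.

We have $u_x=\langle F_x,g\rangle$. So with high probability $(u_x-u_{x'})^2\le O(\log n)\|F_x-F_{x'}\|^2$ for all pairs. Every matched pair straddles the median, which gives $\mathbb E(u_x-u_{x'})^2\ge\mathrm{Var}_\pi(u)$.

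This variance is a nonnegative Gaussian quadratic form with mean $\Phi$, so it exceeds $\Phi/2$ with constant probability. Thus each completed turn decreases $\Phi$, and each turn has constant probability of either failing or removing an $\Omega(1/\log n)$ fraction of $\Phi$. After $R$ turns, $\Phi\le n^{-C}$ for any desired constant $C$. The claim follows because $\pi\ge n^{-O(1)}$. ∎

**Item 1.** A split separates $X_1$ from $X_2$, so each new instance has active weight at most $(1-\eta/4)a$. There are therefore $O(\eta^{-1}\log n)\le\kappa^3$ generations, which also gives the round bound. There are three contributions:

- Deactivated hubs have total weight at most $\kappa^3\cdot4(h/h')A(E)=4\kappa^{-2}A(E)$.
- By (2), a split has $\langle U,a''\rangle\le\kappa^{-5}a$. Hence $\langle U,a'\rangle\le\kappa^{-2}A(E)$.
- A step started from $\pi$ uses a fake pair with probability at most $\eta$. By Markov's inequality, the active hubs left out of kernels have total weight at most $8R\eta A(E)$.

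Their sum is at most $A(E)/(2\kappa)$. The lower bound on nonzero values follows from item 2 of Lemma 4.1.

**Item 2.** Suppose that $P$ is such a walk and contains $e\in K_S$. Then $e$ was active throughout. We show by induction that $P$, together with the ports of its hubs, stays in the instance of $e$.

At a split, each of these junctions is at distance less than $2h$ from $x_e$ under $s+ha''$. Since $e$ stays active, $|\varphi(x_e)-\sigma|\ge2h$. So they all fall on the side of $x_e$, and they remain connected to it. In the end $P$ lies in $S$, which is disjoint from all other clusters.

**Item 3.** For a kernel port $x$, discard the trajectories of its random walk that use a fake pair. Realize every remaining move by a walk of the corresponding flow. The endpoint measure has mass at least $7/8$ and is at most $\frac98\pi$.

Any two such measures overlap in mass at least $\frac78+\frac78-\frac98>\frac12$. So one unit can be sent between any two kernel ports, using at most twice the trajectory measure of each.

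Pair the supplies and demands of each commodity arbitrarily and route the pairs in this way. By stationarity, starting $A(e)$ units at every port causes congestion at most $\kappa^{12}$ per step. The total congestion is at most $2R\kappa^{12}\le\kappa^{13}$, and the walks have size at most $2Rh'\le\kappa^6h$. ∎

## 6 Flow Shortcuts

We need the forward mapping only in a dual form, as a statement about prices.

**Theorem 6.1.** *For some $t=2^{O(\sqrt{\log n})}$ and $\alpha_0=2^{O(\log^{3/4}n)}$, we can construct a network $N^+\supseteq N$ with the following properties, with high probability.*

- *(Forward mapping) Prices $y\ge0$ on the hubs of $N^+$ can be converted into prices $y^\downarrow\ge0$ on the hubs of $N$ with $\langle U,y^\downarrow\rangle\le\alpha_0\langle U,y\rangle$. Every simple walk $P$ in $N$ has a replacement $P'$ in $N^+$ with the same ends, at most $t$ hubs, $c(P')\le\alpha_0c(P)$, and $y(P')\le y^\downarrow(P)$.*
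- *(Backward mapping) A flow in $N^+$ whose demand is supported in $N$ can be converted into a flow in $N$ with the same demand, no larger cost, and at most $\alpha_0$ times the congestion.*

*The construction and both conversions take $k\cdot2^{O(\log^{3/4}n)}$ rounds.*

### 6.1 Shortcutting Walks of Bounded Size

Fix a network, sizes $s$, and a bound $h\le n^{O(1)}$. Start with $a_0\equiv1$. At level $j$, apply Lemma 5.1 with weights $A_j=a_jU$. Let $K_j$ be the union of the kernels and $a'_j$ the function returned. Set
$$a_{j+1}=2a'_j+2a_j\mathbf 1_{E\setminus K_j}.$$
Then $A_{j+1}(E)\le A_j(E)/\kappa$, while nonzero values of $a_j$ stay above $(h\kappa)^{-O(1)}$. Hence $a_L\equiv0$ for some $L=O(\sqrt{\log n})$. Let $t=4\cdot2^L$.

After all levels are computed, add a *center* junction $o_S$ for every cluster $S$ of every level $j$ with a nonempty kernel. For each $e\in K_S$, add a *link* hub $e^j$ of capacity $A_j(e)$, adjacent to $x_e$, to $o_S$, and to a new port.

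For prices $y$ on the enlarged network, define on the old hubs
$$w(e)=y(e)+\sum_{j:\,e\in K_j}a_j(e)\,y(e^j),\qquad y'=t\,w.$$
We call $y'$ the *pullback* of $y$. It satisfies $y'\ge y$ on old hubs and $\langle U,y'\rangle=t\langle U,y\rangle$.

**Lemma 6.2.** *Every old walk $P$ with $s(P)\le h$ has a replacement $P'$ with the same ends, at most $t$ hubs, and $y(P')\le y'(P)$. Each hub of $P'$ is a hub of $P$ or a link.*

*Proof.* Let $t_{-1}=0$ and $t_j=2t_{j-1}+4$, so that $t_{L-1}<t$. We prove by induction on $j<L$ that if $a_{j'}(P)<1$ for all $j'>j$, then $P$ has a replacement with at most $t_j$ hubs and price at most $t_jw(P)$.

For $j=-1$ the walk has no hubs. If $j\ge0$ and $a_j(P)<1$, the induction hypothesis applies directly. So assume $a_j(P)\ge1$.

Since $a_{j+1}(P)<1$, we have $a'_j(P)<1/2$, and the hubs of $P$ outside $K_j$ have $a_j$-weight below $1/2$. Thus the hubs of $P$ in $K_j$ have $a_j$-weight above $1/2$. By item 2 of Lemma 5.1 they all belong to one kernel $K_S$.

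Take the shortest prefix of $P$ whose kernel hubs have $a_j$-weight at least $1/2$. Among these hubs choose $e$ with the cheapest link. Then $y(e^j)\le2(w(P)-y(P))$, so $y(e)+y(e^j)\le2w(P)$. The part $P_1$ of $P$ before this occurrence of $e$ has $a_j(P_1)<1$.

Symmetrically choose a hub $\bar e$ near the end of $P$, and let $P_2$ be the part after it. Replace $P_1$ and $P_2$ by induction, and join them through $e,e^j,o_S,\bar e^j,\bar e$. This adds four hubs and price at most $4w(P)$. ∎

### 6.2 Bootstrapping: Proof of Theorem 6.1

Let $Q=2^{\lceil\log^{3/4}n\rceil}$ and $h=4Qt$. Let $N_0=N$, and let $\Lambda_0$ be its minimum length. Choose $J=O(\log^{1/4}n)$ so that every simple walk in $N$ has length at most $Q^J\Lambda_0$.

For $\beta=1,\dots,J$, apply Section 6.1 to $N_{\beta-1}$ with sizes $s=\lceil c/\Lambda_{\beta-1}\rceil$ and bound $h$. Give the new links the length $\Lambda_\beta=\kappa^6h\Lambda_{\beta-1}$, and call the result $N_\beta$. Set $N^+=N_J$.

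Since $(h\kappa)^J=n^{O(1)}$, all capacities and lengths stay in a polynomial range. In particular one value of $L$, and hence of $t$, serves all stages.

**Simulation.** For each level, take three extra copies of $N_{\beta-1}$. In the first, contract each cluster to obtain its center. In the other two, use the copies of $x_e$ as the link and its port. This exhibits $N_\beta$ as a minor of $N_{\beta-1}^{(3L+1)}$. Hence $N^+$ is a minor of $N^{(\rho)}$ for $\rho=(3L+1)^J$, as promised in Section 3.2.

**Forward mapping.** Let $y^\downarrow$ be the iterated pullback to $N$. We claim that, for any prices $y$ on $N_\beta$, every walk $P$ in $N$ with $c(P)\le Q^\beta\Lambda_0$ has a replacement in $N_\beta$ with at most $t$ hubs, each of length at most $\Lambda_\beta$, and with price at most $y^\downarrow(P)$.

For $\beta=0$ the walk has at most one hub. For $\beta\ge1$, cut $P$ greedily into at most $2Q+1$ pieces, each of which has length at most $Q^{\beta-1}\Lambda_0$ or is a single hub. Replace the pieces of the first kind by induction, using the prices $y'$.

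Because $\Lambda_{\beta-1}\ge Q^{\beta-1}\Lambda_0$, the resulting walk has size at most $(2Q+1)t+Q\le h$. In particular its hubs have length at most $h\Lambda_{\beta-1}$. Lemma 6.2 now proves the claim.

For a simple walk $P$ with at least one hub, use the least suitable $\beta$. Pullbacks only increase prices, so the price bound also holds for prices given on $N_J$. Moreover,
$$c(P')\le t\Lambda_\beta\le tQ(4\kappa^6t)^J\,c(P),\qquad\langle U,y^\downarrow\rangle=t^J\langle U,y\rangle.$$
Both factors are $2^{O(\log^{3/4}n)}$.

**Backward mapping.** We remove the stages from last to first. Suppose the current flow in $N_\beta$ has congestion $\chi$. Its net amounts on the links of a level-$j$ cluster $S$ route a demand on the ports of $K_S$ with $\sum_i|b_i(x_e)|\le\chi A_j(e)$.

Apply Lemma 4.1 inside $S$ with size bound $\kappa^6h$, capacities $\kappa^{13}\chi U$ and accuracy $1/2$. By item 3 of Lemma 5.1 it routes at least half of this demand. The remainder satisfies the same condition, so we repeat $O(\log n)$ times. We route the last $n^{-C}$ fraction along a spanning tree of $S$, and delete the flow on the links. Clusters of one level are processed in parallel.

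A rerouted unit costs at most $\kappa^6h\Lambda_{\beta-1}=\Lambda_\beta$, whereas it previously paid $2\Lambda_\beta$ for two links. The saving covers the tree routing. Summed over all levels, the congestion grows by a factor of at most $\kappa^{14}$. Over all stages it grows by $\kappa^{14J}=2^{O(\log^{3/4}n)}$. ∎

## 7 A Crude Primal–Dual Solver

**Theorem 7.1.** *For some $\alpha=2^{O(\log^{7/8}n)}$ and any demand $b$ with $\|b\|_1\le n^{O(1)}$, in $k\cdot2^{O(\log^{7/8}n)}$ rounds we can find, with high probability, either a flow routing $b$ with norm at most $\alpha$ or an obstruction for $b$.*

*Proof.* Build $N^+$ and let $\eta=2^{-\log^{7/8}n}$. We maintain a flow $f$ in $N$, initially zero. In each phase, let $\nu=1+\|f\|$, and let $p$ and $q$ be the positive and negative parts of $r=b-\partial f$.

Apply Lemma 4.1 to $N^+$ with unit sizes, bound $t$, accuracy $\eta$, and hub capacities $\nu\alpha_0U$. Class $l$ consists of the hubs with length in $[2^l,2^{l+1})$, and its capacity is $\nu\alpha_0/2^l$.

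*Success.* Suppose the flow found has weight at least $(1-2\eta)\|p\|_1$. The class capacities bound its cost by $O(\nu\alpha_0\log n)$. Map it back to $N$ and add it to $f$. Then $\nu$ grows by a factor $O(\alpha_0^2\log n)$, and $\|r\|_1$ shrinks by a factor $2\eta$.

After $O(\log^{1/8}n)$ successful phases, $r$ is small enough to be routed along a spanning tree with norm at most $1$. The total norm is then $2^{O(\log^{7/8}n)}$.

*Failure.* Otherwise let $z_l$ be the class prices and put $\mu=\sum_lz_l/2^l$. The class price of a hub $e$ is at most $\mu c(e)$. Item 1 of Lemma 4.1 gives
$$\langle p,z^+\rangle+\langle q,z^-\rangle+\nu\alpha_0(\langle U,y\rangle+\mu)<\|p\|_1.\tag{3}$$
Let $w=y^\downarrow+\alpha_0\mu c$ and $Z=\langle U,y^\downarrow\rangle+\alpha_0\mu$. Then $Z\le\alpha_0(\langle U,y\rangle+\mu)$.

Decompose any flow routing $r$ in $N$ into simple walks from $p$ to $q$. Each such walk $P$, say of commodity $i$ from $x$ to $x'$, has an admissible replacement by Theorem 6.1. Therefore $z_i^+(x)+w(P)+z_i^-(x')\ge1$.

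Summing over the walks and using (3) gives $T_w(r)>\nu Z$. By (1),
$$T_w(b)\ge T_w(r)-\mathrm{cost}_w(f)>(\nu-\|f\|)Z=Z.$$
So $(y^\downarrow,\alpha_0\mu)$ is an obstruction for $b$. ∎

## 8 Approximate Mincost Flows via Boosting

This section uses Theorem 7.1 only as a black box, and applies to any solver with its guarantee for some $\alpha\ge1$.

### 8.1 Boosting the Cost

Given positive hub lengths $\ell$, call a flow *$\ell$-feasible* if its congestion and its $\ell$-cost are both at most $1$.

**Lemma 8.1.** *Using $O(\alpha^2\epsilon^{-2}\log n)$ iterations, each with one call to the crude solver and $k$ calls to Theorem 3.2, we can find one of the following:*

1. *a flow routing $b$ with congestion at most $9\alpha$ and $\ell$-cost at most $1+\epsilon$;*
2. *potentials $\phi$ with $\langle\phi,\partial f^*\rangle<\langle\phi,b\rangle$ for every $\ell$-feasible flow $f^*$.*

*Proof.* An *atom* $(i,x,e,x')$ is a walk of commodity $i$ through a single hub. Cutting a flow into atoms preserves its loads and its demand, so we consider only flows on atoms.

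Let $\xi=\epsilon/\alpha$. We maintain an $\ell$-feasible flow $f$, starting with weight $n^{-C}$ on every atom for a large constant $C$.

**One iteration.** Run the crude solver on $r=b-\partial f$ with capacities $8U$ and lengths $\ell/\xi$. If it returns a flow, that flow has congestion at most $8\alpha$ with respect to $U$ and $\ell$-cost at most $\alpha\xi=\epsilon$. Adding it to $f$ gives outcome 1.

Otherwise scale the obstruction $(y,\mu)$ so that $8\langle U,y\rangle+\mu=1$. With $w=y+\ell/\xi$ we have $T_w(r)>1$ and $\langle U,y\rangle\le1/8$. Theorem 3.2 gives potentials $\phi$ with
$$\langle\phi,b-\partial f\rangle\ge1/2\tag{4}$$
such that every atom has
$$g(i,x,e,x'):=\frac{\phi_i(x)-\phi_i(x')}{w(e)}\in[-1,1].$$

Let $\zeta=\xi/8$ and multiply the weight of each atom by $e^{\zeta g}$. At each overloaded hub, scale its atoms uniformly so that its load equals its capacity. If the $\ell$-cost then exceeds $1$, scale all atoms so that it equals $1$.

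**Discarding the capacity prices.** Fix any $\ell$-feasible $f^*$. Let $v$ and $v^*$ be the vectors obtained from $f$ and $f^*$ by multiplying the weight of each atom by the $\ell$-length of its hub. Both have sum at most $1$.

On an atom at hub $e$ we have $\phi_i(x)-\phi_i(x')=g\,\ell(e)/\xi+g\,y(e)$. Since both flows respect the capacities,
$$\langle\phi,\partial f^*-\partial f\rangle\le\frac{\langle g,v^*-v\rangle}\xi+2\langle U,y\rangle\le\frac{\langle g,v^*-v\rangle}\xi+\frac14.\tag{5}$$

**Regret.** Consider the nonnegative potential
$$\Delta=\sum\bigl(v^*\ln(v^*/v)-v^*+v\bigr),$$
which is initially $O(\log n)$. The multiplicative update changes it by
$$-\zeta\langle g,v^*\rangle+\sum v\,(e^{\zeta g}-1)\le-\zeta\langle g,v^*-v\rangle+\zeta^2.$$

The scalings do not increase $\Delta$. Each one reduces the $v$-mass of a block from some $Y$ to a bound $Y_0<Y$ that $v^*$ respects on that block. This changes $\Delta$ by at most $Y_0\ln(Y/Y_0)-(Y-Y_0)\le0$.

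Hence, after $I=O(\xi^{-2}\log n)$ iterations, the average of $\langle g,v^*-v\rangle$ is at most $\zeta+O(\log n)/(\zeta I)<\xi/4$. By (5), the average of $\langle\phi,\partial f^*-\partial f\rangle$ is below $1/2$. Comparing with (4) shows that the average of the potentials gives outcome 2.

**Implementation.** The weight of an atom always has the form $\omega_e\,\psi_{i,e}(x)/\psi_{i,e}(x')$. Store $\psi_{i,e}(x)$ on the edge between $x$ and $e$. Loads, net amounts and updates then take $O(k)$ rounds per iteration. ∎

### 8.2 Boosting the Congestion

The last step is the usual multiplicative weights scheme [PST95], used in a similar way in [HHL+24, HJL+25]. Here the lengths $c$ may be zero.

**Theorem 8.2.** *With $O(\alpha\epsilon^{-3}\log n)$ applications of Lemma 8.1, we can find either a flow routing $b$ with norm $1+O(\epsilon)$, or potentials $\phi$ with $\langle\phi,\partial f^*\rangle<\langle\phi,b\rangle$ whenever $\|f^*\|\le1$.*

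*Proof.* Define the constraint values $\Gamma_e(f)=\mathrm{ld}_f(e)/U(e)$ for $e\in E$, and $\Gamma_0(f)=\mathrm{cost}_c(f)$. Let $W=\max\{9\alpha,3/\epsilon\}$.

In each iteration, let $\pi$ be the distribution on $E\cup\{0\}$ with $\pi_j$ proportional to $\exp\bigl(\frac\epsilon W\sum\Gamma_j(f)\bigr)$, where the sum is over the flows found so far. Apply Lemma 8.1 with
$$\ell(e)=\frac1{1+2\epsilon}\left(\frac{\pi_e+\epsilon/|E|}{U(e)}+(\pi_0+\epsilon)\,c(e)\right).$$
These lengths are positive and polynomially bounded. Every flow of norm at most $1$ is $\ell$-feasible, so outcome 2 gives the required potentials.

In outcome 1, the flow satisfies $\langle\pi,\Gamma(f)\rangle+\epsilon\Gamma_0(f)\le1+4\epsilon$. In particular all constraint values are at most $W$. The sum of the exponentials then grows by a factor of at most $\exp\bigl(\frac\epsilon W(1+\epsilon)(1+4\epsilon)\bigr)$.

After $\lceil W\epsilon^{-2}\ln(|E|+1)\rceil$ iterations, the average flow has $\Gamma_j\le\epsilon+(1+\epsilon)(1+4\epsilon)$ for every $j$. ∎

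### 8.3 Proofs of the Main Results

*Proof of Theorems 1.1 and 1.3.* We have $\lambda^*\in[n^{-O(1)},n^{O(1)}]$. Run a binary search on $\lambda$, applying Theorem 8.2 to $\lambda b$. Potentials certify that $\lambda>\lambda^*$. We end with a flow of norm $1+O(\epsilon)$ for some $\lambda$, and with potentials for some $\lambda'\le(1+\epsilon)\lambda$. Scale the flow down to norm $1$, and adjust $\epsilon$ by a constant factor.

The total number of rounds is $k\epsilon^{-5}2^{O(\log^{7/8}n)}$. The factor $k$ comes only from performing the same step for each commodity, which a PRAM does in parallel. Lemma 3.1 now gives both theorems. ∎

*Proof of Corollary 1.2.* Set all costs to zero and use a unit demand from $s$ to $t$. The search above gives potentials $\phi$ for some $\lambda'\le(1+O(\epsilon))\lambda^*$. Let $f^*$ send $U(e)$ units across each hub, from its highest junction to its lowest. Then
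$$\sum_eU(e)\Bigl(\max_{x\sim e}\phi(x)-\min_{x\sim e}\phi(x)\Bigr)<\lambda'\bigl(\phi(x_s)-\phi(x_t)\bigr).$$
Choose a uniform threshold between $\phi(x_t)$ and $\phi(x_s)$. The hubs with junctions on both sides form an $s$-$t$ cut of expected capacity below $\lambda'$. By Markov's inequality, one of $O(\epsilon^{-1}\log n)$ trials has capacity at most $(1+\epsilon)\lambda'$ with high probability. Every cut has capacity at least $\lambda^*$. ∎

## 9 Conclusions and Open Problems

Up to subpolynomial factors, approximate mincost flow with vertex capacities has the same worst-case round complexity as an approximate shortest path. Two questions remain.

**Polylogarithmic overhead.** Section 8 loses only $\mathrm{poly}(\alpha,\log n,1/\epsilon)$. On a PRAM, transshipment has nearly-linear work and polylogarithmic depth [RGH+22]. For the polylogarithmic-depth question of [HJL+25], it is therefore enough to answer the following.

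**Open Problem 9.1.** *Can Theorem 7.1 be achieved for vertex capacities with $\alpha=\mathrm{polylog}(n)$, nearly-linear work and polylogarithmic depth?*

**Many commodities.** Our round bound multiplies $k$ by $\sqrt n+D$, and we do not know whether this is necessary.

**Open Problem 9.2.** *What is the optimal joint dependence of the round complexity on $k$, $n$ and $D$?*
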